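\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CH}{\mathcal C_{s,d}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp magnetic Hardy-Lieb-Thirring inequalities]{Sharp Hardy-Lieb-Thirring inequalities with arbitrary magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant, uniform in the magnetic field, in the Hardy-Lieb-Thirring inequality for the sum of the negative eigenvalues of $|D-A|^{2s}-\CH|x|^{-2s}-V$, where $d\geq2$ and $0<s<1$. If $d\geq 3$ and $s\leq 1/2$, or if $d\geq 8s$, it equals the best constant for a single eigenvalue without a field. This covers the three-dimensional relativistic operator at the critical coupling $2/\pi$. We also prove the magnetic inequality, with a non-sharp constant, for all positive moments in the remaining range $1<s<d/2$.
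\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

This paper is about the best constant in the Hardy-Lieb-Thirring inequality and about whether a magnetic field can change it. We begin by recalling three inequalities. Precise definitions follow in the next section.

The first is Hardy's inequality $(-\Delta)^s\geq \CH|x|^{-2s}$ on $\R^d$. It holds for $0<s<d/2$ with the sharp constant \cite{He,Ya}
\[
\CH=2^{2s}\,\frac{\Gamma((d+2s)/4)^2}{\Gamma((d-2s)/4)^2}\,.
\]
The second is a Lieb-Thirring inequality \cite{LT} for what is left of the kinetic energy after the Hardy term is subtracted. With $D=-i\nabla$ and $\gamma>0$ it reads
\begin{equation}\label{eq:hlt}
\tr\big(|D-A|^{2s}-\CH|x|^{-2s}-V\big)_-^\gamma\leq L_{\gamma,d,s}\int_{\R^d}V_+^{\gamma+d/2s}\,dx\,.
\end{equation}
Ekholm and Frank \cite{EF} proved it for $s=1$ and $A=0$. Frank, Lieb and Seiringer \cite{FLS} proved it for $s\leq1$ and all vector potentials $A$. They used the case $d=3$, $s=1/2$, $\gamma=1$ to obtain stability of relativistic matter in magnetic fields at the critical charge.

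The third inequality is \eqref{eq:hlt} with $A=0$ and with only the lowest eigenvalue on the left side. It is equivalent to a Gagliardo-Nirenberg inequality for a single function, and its best constant is a lower bound for $L_{\gamma,d,s}$. For $d\geq3$ its optimizers have been classified by Guo, Wu and Zhang \cite{GWZ}.

Frank \cite{Fr} extended \eqref{eq:hlt} to all $0<s<d/2$ when $A=0$. For $s\leq1$ he showed that a magnetic field costs at most a factor $(e/p)^p\Gamma(p+1)$, where $p=\gamma+d/2s$, and he left open whether such a factor is needed. Logarithmic bounds at $\gamma=0$ are proved in \cite{DFLNN}, and optimizers for finitely many eigenvalues are studied in \cite{CGW}. None of these papers finds the best constant in \eqref{eq:hlt}. Without the Hardy term, and for $s=1$, the one-eigenvalue constant is known to be optimal for $d=1$ and $1/2\leq\gamma<3/2$ \cite{HLT,RS,OA}, and for $d=2$, $A=0$ and small $\gamma$ \cite{FI}.

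We show that, for $\gamma=1$ and in an explicit range of $d$ and $s$, the second and third inequalities have the same best constant. The range contains the relativistic case. Thus neither further eigenvalues nor a magnetic field increase the constant.

There are two obstacles. First, adding dilates of the one-particle optimizer at widely separated scales gives near-optimizers with any number of bound states, so nothing may be lost at any scale. Second, there is no diamagnetic inequality for sums of eigenvalues, and a magnetic field destroys the decomposition into partial waves. We deal with the first obstacle by cutting space into annuli, each of which pays for exactly one eigenvalue. For the second we use the Hopf map, which turns two magnetic states into non-magnetic trial functions.

We also remove the restriction $s\leq 1$ from the magnetic inequality \eqref{eq:hlt}. This is a separate and much shorter argument, and it does not give the best constant.

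\section{Main Results}

\subsection{The sharp inequality}

Let $0<s<\min\{1,d/2\}$ and $A\in L^2_{\rm loc}(\R^d,\R^d)$. As in \cite{FLS}, $H_{s,A}$ is the non-negative operator generated by the closure of the form
\[
h_{s,A}[u]:=\big\||D-A|^su\big\|^2-\CH\big\||x|^{-s}u\big\|^2,
\]
for which $C_0^\infty(\R^d\setminus\{0\})$ is a core. The index $A$ is omitted if $A=0$. Throughout the paper
\[
\kappa:=d/2s,\qquad p:=\kappa+1,\qquad r:=1+1/\kappa\,.
\]
The one-particle constants are
\begin{equation}\label{eq:L1}
K^{(1)}_{d,s}:=\inf_{\|u\|=1}\frac{h_s[u]}{\int|u|^{2r}dx}\,,\qquad
L^{(1)}_{d,s}:=\frac{\kappa^\kappa}{p^p}\big(K^{(1)}_{d,s}\big)^{-\kappa}.
\end{equation}
The infimum is positive by \cite{FLS}. Since
\begin{equation}\label{eq:legendre}
K^{(1)}_{d,s}\rho^r=\max_{V\geq0}\big(V\rho-L^{(1)}_{d,s}V^p\big),\qquad \rho\geq0,
\end{equation}
$L^{(1)}_{d,s}$ is the smallest $L$ such that $H_s-V\geq-L\int V_+^p\,dx$ for all $V$.

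\begin{theorem}[{\bf Sharp Hardy-Lieb-Thirring inequality}]\label{main}
Let $d\geq2$ and $0<s<1$, and assume that
\begin{equation}\label{eq:range}
d\geq 8s\qquad\text{or}\qquad d=3,\ s\leq1/2\,.
\end{equation}
Then for all $A\in L^2_{\rm loc}(\R^d,\R^d)$ and all real $V\in L^{1+d/2s}(\R^d)$
\begin{equation}\label{eq:main}
\tr\big(|D-A|^{2s}-\CH|x|^{-2s}-V\big)_-\leq L^{(1)}_{d,s}\int_{\R^d}V_+^{1+d/2s}\,dx\,.
\end{equation}
The constant is best possible.
\end{theorem}

Condition \eqref{eq:range} holds for all $s\leq1/2$ if $d\geq3$, and for all $s<1$ if $d\geq8$. It implies $\kappa\geq3$. By \eqref{eq:legendre} and the variational principle, the theorem is equivalent to

\begin{corollary}[{\bf Kinetic energy inequality}]\label{kinetic}
Under the assumptions of Theorem \ref{main}, if $u_1,\dots,u_N\in\dom h_{s,A}$ are orthonormal in $L^2(\R^d)$, then
\[
\sum_{j=1}^Nh_{s,A}[u_j]\geq K^{(1)}_{d,s}\int_{\R^d}\Big(\sum_{j=1}^N|u_j|^2\Big)^{1+2s/d}dx\,.
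\]
\end{corollary}

\begin{remark}
For $d=3$ and $s=1/2$, Lemma \ref{trial} below gives $L^{(1)}_{3,1/2}>191$, whereas the semiclassical constant is $1/(24\pi^2)$. Our proof depends on $L^{(1)}_{d,s}$ being large, and this is the origin of \eqref{eq:range}. We do not expect that condition to be optimal. We do not determine the best constant for $\gamma\neq1$, nor outside \eqref{eq:range}, for instance for $d=3$ and $1/2<s\leq1$.
\end{remark}

\subsection{Higher powers}

For $s>1$ we define the left side of \eqref{eq:hlt} through the min-max values of the form $h_{s,A}[u]-\int V|u|^2dx$ on $\dom|D-A|^s$.

\begin{theorem}[{\bf Magnetic inequality of higher order}]\label{higher}
Let $1<s<d/2$ and $\gamma>0$. Then \eqref{eq:hlt} holds for all $A\in L^2_{\rm loc}(\R^d,\R^d)$ and all real $V\in L^{\gamma+d/2s}(\R^d)$, with a constant depending only on $\gamma$, $d$ and $s$.
\end{theorem}

\subsection{Outline of the paper}

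\begin{itemize}
\item In Section \ref{sec:cyl} we rewrite $h_{s,A}$ as a local form on a cylinder.
\item In Section \ref{sec:two} we bound the energy of two magnetic states on a cross-section of the cylinder.
\item In Section \ref{sec:small} we prove \eqref{eq:main} for potentials lying below an explicit multiple of $|x|^{-2s}$.
\item In Section \ref{sec:proof} we show that maximizing potentials satisfy this bound, which proves Theorem \ref{main}.
\item Section \ref{sec:higher} contains the proof of Theorem \ref{higher}.
\item Appendix \ref{app} verifies the numerical inequalities used along the way. They reduce to finitely many evaluations of explicit functions.
\end{itemize}

\section{Passage to a Cylinder}\label{sec:cyl}

In Sections \ref{sec:cyl}--\ref{sec:small} we make the assumptions of Theorem \ref{main} on $d$ and $s$. We also assume that $A$ is smooth and bounded with $x\cdot A(x)=0$.

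\subsection{The extension}

We use the extension principle of Caffarelli and Silvestre \cite{CS}. It follows from the spectral theorem for any non-negative operator (see \cite{ST}). There is a constant $N_s>0$ such that
\[
\big\||D-A|^su\big\|^2=N_s\min_{U(\cdot,0)=u}\int_0^\infty\!\!\int_{\R^d}\big(|\partial_zU|^2+|(D-A)U|^2\big)z^{1-2s}\,dx\,dz\,,
\]
and the minimizer depends linearly on $u$. As in \cite{FF}, we pass to polar coordinates in the half-space. Let $\Sigma:=\{\theta\in\Sph^d:\theta_{d+1}>0\}$, with boundary $\Sph:=\Sph^{d-1}$, and write
\[
(x,z)=e^{\tau/s}\theta,\qquad U=(s/|\Sph|)^{1/2}e^{-(\kappa-1)\tau}v(\tau,\theta)\,.
\]
We normalize with the number
\begin{equation}\label{eq:nu}
\nu:=\sum_{j=0}^\infty\big((\kappa-1+2j/s)^{-2}-(\kappa+1+2j/s)^{-2}\big)\leq(\kappa-1)^{-2}.
\end{equation}
Let $\langle\cdot\rangle$ be the mean over $\Sph$. For functions on $\Sigma$ put
\begin{gather*}
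\|f\|_\Sigma^2:=\frac{N_ss^2}{\nu\CH|\Sph|}\int_\Sigma|f|^2\theta_{d+1}^{1-2s}\,d\theta,\qquad\|f\|_\Sph^2:=\langle|f|^2\rangle,\\
a_\tau[f]:=s^{-2}\|(\nabla_\theta-iA_\tau)f\|_\Sigma^2+(\kappa-1)^2\|f\|_\Sigma^2-\nu^{-1}\|f\|_\Sph^2\,.
\end{gather*}
Here $A_\tau:=e^{\tau/s}(A(x),0)$, which is tangent to $\Sigma$ by the gauge condition. For an interval $I$ and a function $W\geq0$ on $\R\times\Sph$ let
\begin{align*}
t_I[v]&:=\int_I\big(\|v'\|_\Sigma^2+a_\tau[v]\big)d\tau,& m_I[v]&:=\int_Ie^{2\tau}\|v\|_\Sph^2\,d\tau,\\
W_I[v]&:=\int_I\langle W|v|^2\rangle\,d\tau,& \cM_I(W)&:=\Lambda\int_I\langle W^p\rangle e^{-2\tau}d\tau,
\end{align*}
where $v'=\partial_\tau v$ and $\Lambda:=L^{(1)}_{d,s}(\nu\CH)^\kappa|\Sph|/s$. We write $a^0$ and $t^0_I$ if $A=0$.

Let $v$ come from the minimizing extension of $u\in C_0^\infty(\R^d\setminus\{0\})$, and let
\begin{equation}\label{eq:VW}
V=\nu\CH|x|^{-2s}W\,.
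\end{equation}
By Hardy's inequality in the half-space, $\int_\R\|v\|_\Sigma^2\,d\tau<\infty$, so the cross term in the radial derivative integrates to zero. Hence $\|u\|^2=m_\R[v]$ and
\begin{equation}\label{eq:dict}
\begin{split}
h_{s,A}[u]-\int V|u|^2dx&=\nu\CH\big(t_\R[v]-W_\R[v]\big),\\
L^{(1)}_{d,s}\int V^pdx&=\nu\CH\,\cM_\R(W)\,.
\end{split}
\end{equation}

\subsection{The cross-section}

The group $O(d)$ acts on $\Sigma$ through the first $d$ coordinates. The words `invariant' and `average' refer to this action. We fix the constants
\[
w_*:=\frac35,\qquad\vartheta:=\Big(1-\frac{w_*}{p^2}\Big)^{-1},\qquad G:=\begin{cases}8.1&\text{if }\kappa<4,\\5.76&\text{if }\kappa\geq4.\end{cases}
\]
Note that $\vartheta w_*\leq5/8$, and that $\kappa<4$ occurs only for $d=3$, $s\leq1/2$.

\begin{lemma}\label{section}
{\rm(a)} There is an invariant $\phi$ with $\phi=1$ on $\Sph$ and $\|\phi\|_\Sigma=1$ such that, for $b\in\C$ and invariant $g$ vanishing on $\Sph$,
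\[
a^0[b\phi+g]=a^0[g]\geq p^2\|g\|_\Sigma^2\,.
\]
{\rm(b)} For all $f$ one has $a_\tau[f]\geq p^2(\|f\|_\Sigma-\|f\|_\Sph)^2$.

\noindent{\rm(c)} If $f$ has average zero, then $a^0[f]\geq4\|f\|_\Sph^2$ and $a^0[f]\geq G\|f\|_\Sigma^2+w_*\|f\|_\Sph^2$.
\end{lemma}

\begin{proof}
We decompose $a^0$ according to spherical harmonics $Y$ on $\Sph$ of degree $\ell$, with $\|Y\|_\Sph=1$. The function $z^{2s}|x|^\ell Y$ solves $\operatorname{div}(z^{1-2s}\nabla U)=0$, vanishes at $z=0$, and is a positive multiple of $Y$ elsewhere. Hence the lowest eigenvalue of $a^0$ in this sector, with a Dirichlet condition on $\Sph$, is $(p+\ell/s)^2$. It follows that
\[
T_\ell(\zeta):=\min\{a^0[f]+\zeta\|f\|_\Sigma^2:\ f\text{ in the sector of }Y,\ f|_\Sph=Y\}
\]
is well defined and analytic for $\zeta>-(p+\ell/s)^2$.

Let $\delta:=(d-2s)/2$. For small real $\xi$ and $\zeta=-\xi^2/s^2$, the minimizer is the angular part of the extension of $|x|^{-\delta-\xi}Y$. The operator $(-\Delta)^s$ multiplies this function by $\Psi_\ell(\xi)|x|^{-2s}$, where (see \cite{Ya})
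\[
\Psi_\ell(\xi)=2^{2s}\prod_\pm\frac{\Gamma(s+(\delta+\ell\pm\xi)/2)}{\Gamma((\delta+\ell\pm\xi)/2)}\,.
\]
Integration by parts gives $1+\nu T_\ell(\zeta)=\Psi_\ell(\xi)/\CH$. By the product formula for $\Gamma$ and analyticity,
\begin{equation}\label{eq:product}
1+\nu T_\ell(\zeta)=\frac{\Psi_\ell(0)}{\Psi_0(0)}\prod_{j=0}^\infty\frac{1+\zeta/n_{\ell,j}^2}{1+\zeta/(n_{\ell,j}+2)^2}\,,\qquad n_{\ell,j}:=\kappa-1+\frac{\ell+2j}s\,.
\end{equation}

Let $\phi$ be the minimizer for $\ell=0$ and $\zeta=0$. Then $a^0[\phi]=T_0(0)=0$, and $\|\phi\|_\Sigma^2=T_0'(0)=1$ by \eqref{eq:nu}. By minimality, $\phi$ is $a^0$-orthogonal to functions vanishing on $\Sph$. This proves (a), and hence (b) for invariant $f$ and $A=0$. Replacing a general $f$ by the square root of the average of $|f|^2$ preserves both norms, and the value of $a^0$ on the new function is at most $a_\tau[f]$. This proves (b).

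The forms in the sectors increase with $\ell$. So (c) follows from
\begin{equation}\label{eq:gap}
T_1(0)\geq4,\qquad T_1(-G)\geq w_*\,,
\end{equation}
which we derive from \eqref{eq:product} in Appendix \ref{app:gap}.
\end{proof}

\subsection{The one-particle constant}

Put $c:=(p\Lambda)^{-1/\kappa}$ and $k:=c/r$, so that $ky^r=\max_{w\geq0}(wy-\Lambda w^p)$. Let $v$ be invariant, with $t^0_\R[v]+m_\R[v]<\infty$ and $\|v\|_\Sigma$ bounded near $-\infty$. Then \eqref{eq:L1} and the extension principle give
\begin{equation}\label{eq:gn}
t^0_\R[v]\,m_\R[v]^{1/\kappa}\geq k\int_\R y^re^{-2\tau}d\tau,\qquad y:=e^{2\tau}\|v\|_\Sph^2\,.
\end{equation}
(One first cuts $v$ off linearly on $[-2R,-R]$ and then lets $R\to\infty$.)

\begin{lemma}\label{trial}
One has $c\leq\kappa^{-2}\min\{C_0(\kappa),6\}$, where
\[
C_0(\kappa):=(1+1/\kappa)^2\big(\Gamma(\kappa+1)/2\big)^{1/\kappa}.
\]
\end{lemma}

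\begin{proof}
We insert $v=F(\tau)\phi$ in \eqref{eq:gn}. For $F=\exp(-e^{2\tau/\kappa})$, the quantities $t^0_\R$, $m_\R$ and $\int y^re^{-2\tau}$ equal $1/(2\kappa)$, $2^{-\kappa-1}\Gamma(\kappa+1)$ and $\kappa/(4r)$. This gives the first bound. For $F=(1-e^{2\tau/\kappa})_+$ they equal $1/\kappa$, $1/((\kappa+1)(\kappa+2))$ and $\kappa/(6+4/\kappa)$. Hence $c\kappa^2\leq6e^{5/(3\kappa)}20^{-1/\kappa}\leq6$.
\end{proof}

\section{Two States in a Magnetic Field}\label{sec:two}

In this section $\tau$ is fixed, and $W$ is a function on $\Sph$ with $0\leq W\leq w_*$. We put
\[
w:=\langle W^2\rangle^{1/2},\qquad q[f]:=a_\tau[f]-\langle W|f|^2\rangle,\qquad\beta:=\sqrt{(G-5/8)/2}\,.
\]
Part (c) of the next proposition says that no magnetic field can produce two states of low energy on a cross-section.

\begin{proposition}\label{two}
{\rm(a)} If $f_0$ is the average of $|f|$, then $q[f]\geq a^0[f_0]-w\|f_0\|_\Sph^2$.

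\noindent{\rm(b)} $q[f]\geq-\vartheta w\|f\|_\Sigma^2$.

\noindent{\rm(c)} If $\sigma_1^2\geq\sigma_2^2$ are the eigenvalues of the Gram matrix of $f_1,f_2$ with respect to $\|\cdot\|_\Sigma$, then
\[
q[f_1]+q[f_2]\geq-\vartheta w\,\sigma_1^2+\beta^2\sigma_2^2\,.
\]
\end{proposition}

\begin{proof}
Write $|f|=f_0+f_\perp$. Since $\langle(W-\langle W\rangle)^2\rangle\leq2w_*(w-\langle W\rangle)$, Schwarz's inequality gives
\[
2\langle Wf_0f_\perp\rangle\leq(w-\langle W\rangle)\|f_0\|_\Sph^2+2w_*\|f_\perp\|_\Sph^2\,.
\]
Therefore $\langle W|f|^2\rangle\leq w\|f_0\|_\Sph^2+3w_*\|f_\perp\|_\Sph^2$. Together with $a_\tau[f]\geq a^0[f_0]+a^0[f_\perp]$ and Lemma \ref{section}(c), this proves (a). Part (b) follows from (a) and Lemma \ref{section}(b) by minimizing over $\|f_0\|_\Sph$.

For (c), let $q^0$ be the form $q$ with $A=0$. Let $\mu_1\leq\mu_2$ be its two lowest eigenvalues and $\psi$ a normalized real ground state. By (b), $\mu_1\geq-\vartheta w$. On the subspace $\langle f\rangle=0$, Lemma \ref{section}(a) and (c) give $q^0[f]\geq G\|f\|_\Sigma^2$. Hence $\mu_2\geq G$.

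Let $e_1,e_2$ be orthonormal. Using the Hopf map, define
\[
\varrho:=(|e_1|^2+|e_2|^2)^{1/2},\qquad n:=\varrho^{-1}\big(|e_1|^2-|e_2|^2,\,2e_1\overline{e_2}\big)\in\R\times\C=\R^3 ,
\]
with $n=0$ where $\varrho=0$. Then $n$ is a Lipschitz function of $(e_1,e_2)$ and $|n|=\varrho$. We claim that
\[
\tfrac34|\nabla\varrho|^2+\tfrac14|\nabla n|^2\leq|(\nabla-iA_\tau)e_1|^2+|(\nabla-iA_\tau)e_2|^2\quad\text{a.e.}
\]
A constant unitary transformation of $(e_1,e_2)$ rotates $n$, so it suffices to check this at a point where $(e_1,e_2)=(\varrho,0)$ with $\varrho>0$. There $\nabla\varrho=\re\nabla e_1$ and $\nabla n=(\re\nabla e_1,2\nabla\overline{e_2})$. The left side is thus $|\re\nabla e_1|^2+|\nabla e_2|^2$, and the claim follows.

By orthonormality, $\varrho$ is orthogonal to every component of $n$, and $\|\varrho\|_\Sigma^2=\|n\|_\Sigma^2=2$. We apply Bessel's inequality to $\varrho$ and the component of $n$ in the direction of the vector $(\psi,n)$. This gives $(\psi,\varrho)^2+|(\psi,n)|^2\leq2$. Consequently
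\begin{align*}
q[e_1]+q[e_2]&\geq\tfrac34q^0[\varrho]+\tfrac14q^0[n]\\
&\geq2\mu_2-(\mu_2-\mu_1)\big(\tfrac34(\psi,\varrho)^2+\tfrac14|(\psi,n)|^2\big)\\
&\geq\tfrac12(3\mu_1+\mu_2)\geq\tfrac12(G-3\vartheta w)\,.
\end{align*}

By the singular value decomposition there are orthonormal $e_1,e_2$ with
\[
q[f_1]+q[f_2]=(\sigma_1^2-\sigma_2^2)\,q[e_1]+\sigma_2^2\big(q[e_1]+q[e_2]\big).
\]
Now (c) follows from (b), the preceding bound and $\vartheta w\leq5/8$.
\end{proof}

\section{Potentials Below a Multiple of the Hardy Weight}\label{sec:small}

In this section $0\leq W\leq w_*$ has compact support in $\R\times\Sph$, and $w(\tau):=\langle W(\tau)^2\rangle^{1/2}$. Note that $w^p\leq\langle W^p\rangle$.

For a half-line $I=(\tau_0,\infty)$, let $\cQ_I$ be the Hilbert space of all $v$ with $t_I[v]+m_I[v]<\infty$. No condition is imposed at $\tau_0$. By Lemma \ref{section}(b), $\|v\|_\Sigma\in L^2(I)$ for such $v$. Let $\lambda_j(\tau_0)$ be the supremum of all $\lambda\geq0$ for which $t_I-W_I+\lambda m_I$ is negative definite on some $j$-dimensional subspace of $\cQ_I$. We put $\lambda_j(\tau_0)=0$ if there is no such $\lambda$. Our goal is

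\begin{proposition}\label{bounded}
One has $\sum_j\lambda_j(\tau_0)\leq\cM_I(W)$.
\end{proposition}

The proof uses Neumann bracketing with pieces adapted to the potential, each carrying at most one bound state. This is a classical device; see in particular Weidl \cite{We}. Here the pieces must be chosen so that nothing is lost in the constant. A different decomposition into pieces with one bound state underlies \cite{FI}.

\subsection{The lowest eigenvalue}

We first show that the Neumann boundary does not increase the one-particle constant.

\begin{lemma}\label{neumann}
Let $v\in\cQ_I$ with $m_I[v]\leq1$.

\noindent{\rm(a)} If $A=0$, $v$ is invariant and $0\leq g(\tau)\leq3/4$, then
\[
\int_Ig\|v\|_\Sph^2\,d\tau-t^0_I[v]\leq\Lambda\int_Ig^pe^{-2\tau}d\tau .
\]
{\rm(b)} In general, $W_I[v]-t_I[v]\leq\cM_I(W)$.
\end{lemma}

\begin{proof}
Part (b) follows from (a) and Proposition \ref{two}(a). To prove (a), put
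\[
y:=e^{2\tau}\|v\|_\Sph^2,\qquad j:=e^{-2\tau}\min\{ky^r,3y/4\},\qquad E:=\int_Ij\,d\tau<\infty\,.
\]
Since $gy-\Lambda g^p\leq e^{2\tau}j$, it suffices to show that $t^0_I[v]\geq E$. Suppose that $t^0_I[v]<E$. We shall construct a function violating \eqref{eq:gn}.

\emph{Step 1.} The function $n:=\|v'\|_\Sigma^2+a^0[v]+Ey/\kappa-rj$ has negative integral over $I$. Choose $\tau_*$ in the set $\{n<0\}$, close to its essential infimum. Then $n(\tau_*)<0$ and $\int_{\tau_*}^\infty n<0$. With $I_*:=(\tau_*,\infty)$, define $T,M,J\in[0,1]$ by $t^0_{I_*}[v]=ET$, $m_{I_*}[v]=M$ and $\int_{I_*}j=EJ$. Let $a_*,y_*,j_*$ be the values of $a^0[v],y,j$ at $\tau_*$. Since $r\leq4/3$,
\begin{equation}\label{eq:star}
T+M/\kappa<rJ,\qquad a_*+Ey_*/\kappa<rj_*\leq e^{-2\tau_*}y_*\,.
\end{equation}

In particular $Ee^{2\tau_*}\leq\kappa$ and $a_*\leq\|v(\tau_*)\|_\Sph^2$. By Lemma \ref{section}(b), the latter implies $\|v(\tau_*)\|_\Sph\leq\frac43\|v(\tau_*)\|_\Sigma$. The same lemma gives
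\[
\|v(\tau_*)\|_\Sigma^2\leq2\int_{I_*}\|v'\|_\Sigma\|v\|_\Sigma\,d\tau\leq2\sqrt E\big(e^{-\tau_*}+\sqrt E/p\big).
\]
Hence $y_*\leq\frac{32}9(\sqrt\kappa+1)\leq4p$, that is, $\zeta:=y_*/(2p)\leq2$.

\emph{Step 2.} Write $v(\tau_*)=b\phi+f$ with $f=0$ on $\Sph$. Keep $v$ on $I_*$, and continue it to $\tau<\tau_*$ by $b\phi+e^{p(\tau-\tau_*)}f$. By Lemma \ref{section}(a), the new part contributes at most $a_*/p$ to $t^0$, and it contributes $p\zeta$ to $m$. Its contribution to the right side of \eqref{eq:gn} is
\[
\frac\kappa2\,ky_*^re^{-2\tau_*}\geq\frac\kappa2\,j_*\geq\frac{\kappa^2a_*}{2p}+E\kappa\zeta\,,
\]
where we used \eqref{eq:star}. Thus \eqref{eq:gn} implies
\begin{equation}\label{eq:contra}
(ET+a_*/p)(M+p\zeta)^{1/\kappa}\geq E(J+\kappa\zeta)+\kappa^2a_*/(2p)\,.
\end{equation}
However, $(M+p\zeta)^{1/\kappa}\leq(3+2\kappa)^{1/\kappa}\leq3<\kappa^2/2$. Moreover, by the arithmetic-geometric mean inequality and \eqref{eq:star},
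\[
T(M+p\zeta)^{1/\kappa}\leq\Big(\frac{T+M/\kappa}r+\zeta\Big)^r<(J+\zeta)^r\leq J+\kappa\zeta\,.
\]
The last inequality holds on $[0,1]\times[0,2]$ by convexity, because it holds at the four corners. This contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Auxiliary material}

We need two facts about one-dimensional forms. Euler's constant is denoted by $\gamma_E$.

\begin{lemma}\label{riccati}
Let $g\geq0$ be bounded and $E>0$. Assume that
\[
\int_I\big(F'^2+(Ee^{2\tau}-g)F^2\big)d\tau\geq0
\]
whenever $F',e^\tau F\in L^2(I)$. Put $\tau_D:=\log(2/\sqrt E)-\gamma_E$. Then for $\tau_0\leq\sigma<\tau_D$ and $F\in H^1(\tau_0,\sigma)$
\[
\int_{\tau_0}^\sigma(F'^2-gF^2)\,d\tau+\frac{F(\sigma)^2}{\tau_D-\sigma}\geq0\,.
\]
\end{lemma}

\begin{proof}
Let $K_0$ be the modified Bessel function. The function $h:=K_0(\sqrt Ee^\tau)$ solves $h''=Ee^{2\tau}h$. It is convex, and asymptotic to $\tau_D-\tau$ at $-\infty$. Hence $b_K:=-h'/h$ and $b_0:=1/(\tau_D-\tau)$ satisfy $b_K\leq b_0$ for $\tau<\tau_D$.

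Let $f''=(Ee^{2\tau}-g)f$ with $f(\tau_0)=1$ and $f'(\tau_0)=0$, and put $b_1:=-f'/f$. As long as $f>0$, we may test the assumption with $f$, continued beyond $\tau$ by a multiple of $h$. This gives $b_1(\tau)\leq b_K(\tau)$, and so $f$ never vanishes.

For $b:=b_1+b_0-b_K$, the three Riccati equations give
\[
b'-b^2-g=2(b_0-b_K)(b_K-b_1)\geq0 .
\]
Moreover $b(\tau_0)\geq0$ and $b(\sigma)\leq b_0(\sigma)$. The assertion follows by expanding $\int_{\tau_0}^\sigma(F'+bF)^2\geq0$.
\end{proof}

Let $X$ be an exponential random variable of mean one. For expressions in $X$ we write $\|\cdot\|_q$ for the $L^q$-norm with respect to its law.

\begin{lemma}\label{bargmann}
Let $x_0,\ell,\alpha>0$, let $g\geq0$, and assume that $\int_0^\ell F'^2dx+F(0)^2/x_0\leq1$. Then $\int_0^\ell gF^2dx$ is bounded both by $\int_0^\ell(x_0+x)g\,dx$ and by
\[
\Big(\frac{\kappa-1}{2\alpha}\Big)^{1-1/\kappa}\Big\|x_0+\frac{\kappa-1}{4\alpha}X\Big\|_3\Big(\int_0^\ell g^\kappa e^{2\alpha x}dx\Big)^{1/\kappa}.
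\]
\end{lemma}

\begin{proof}
The Green's function of the form is $K(x,x')=x_0+\min\{x,x'\}$, and we must bound the norm of $g^{1/2}Kg^{1/2}$. Its trace gives the first bound, which is Bargmann's \cite{Ba}. Put $\kappa':=\kappa/(\kappa-1)$ and $\omega:=2\alpha/(\kappa-1)$. By H\"older's inequality, the Hilbert-Schmidt norm is at most
\[
\Big(\int_0^\ell g^\kappa e^{2\alpha x}dx\Big)^{1/\kappa}\Big(\int_0^\infty\!\!\int_0^\infty K^{2\kappa'}e^{-\omega(x+x')}dx\,dx'\Big)^{1/(2\kappa')}.
\]
The second factor equals $\omega^{-1/\kappa'}\|x_0+X/(2\omega)\|_{2\kappa'}$, and $2\kappa'\leq3$.
\end{proof}

\subsection{The choice of the annuli}

The next lemma is the main step. It shows that the potential has already paid for the lowest eigenvalue before it can bind a second state.

\begin{lemma}\label{cut}
Assume that $\lambda_1(\tau_0)>0$, and let $J=(\tau_0,\tau_1)$ be a bounded interval with $\cM_J(W)=\lambda_1(\tau_0)$. Then $t_J-W_J$ is not negative definite on any two-dimensional space.
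\end{lemma}

\begin{proof}
A translation in $\tau$ multiplies $\lambda_1$ and $\cM$ by the same factor, so we may assume that $\lambda_1(\tau_0)=1$. We use the following parameters.
\[
\begin{array}{c|ccccc}
&\ell_*&x_0&\tau_c&\alpha&\bar m\\\hline
3\leq\kappa<4&1.3&0.525&-0.49&3/2&4.16\\
\kappa\geq4&1.25&0.65&-0.6&2&8.81
\end{array}
\]
They satisfy
\begin{equation}\label{eq:param}
\begin{gathered}
\coth(\beta\ell_*)\leq\beta x_0,\qquad\tfrac58\big(\ell_*x_0+\ell_*^2/2\big)<1,\\
\tau_c+x_0\leq\log2-\gamma_E-\tfrac p2\log\vartheta\,.
\end{gathered}
\end{equation}
The last right side increases with $p$. It exceeds $0.039$ at $p=4$ and $0.055$ at $p=5$.

\emph{Step 1. Decay of the ground state.} The form $W_I$ is compact on $\cQ_I$. Hence $W_I-t_I$ attains its maximum $1$ under the constraint $m_I=1$ at some $v$. Put $y:=e^{2\tau}\|v\|_\Sph^2$ and $m_b:=\int_Ie^{2b\tau}y\,d\tau$. For $0<b<p$, Lemma \ref{section}(b) gives
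\[
a_\tau[v]-b^2\|v\|_\Sigma^2\geq-\mu(b)\|v\|_\Sph^2,\qquad\mu(b):=\frac{b^2}{1-b^2/p^2}\,.
\]
We test the equation for $v$ with $\xi^2v$, where $\xi:=e^{b\min\{\tau,R\}}$, and drop the term $\|(\xi v)'\|_\Sigma^2$. This gives
\[
\int_I\xi^2\big(a_\tau[v]-b^2\|v\|_\Sigma^2+(e^{2\tau}-w_*)\|v\|_\Sph^2\big)d\tau\leq0 .
\]
Letting $R\to\infty$ we obtain $m_b\leq(w_*+\mu(b))m_{b-1}$. Since $m_0=1$ and $m_{1/2}\leq m_1^{1/2}$, it follows that $m_\alpha\leq\bar m$. Define $\chi\in[0,1]$ by $\int_Je^{2\alpha\tau}y\,d\tau=\chi\bar m$.

\emph{Step 2. The shape of the potential.} Let $\widetilde W:=c\,(e^{2\tau}|v|^2)^{1/\kappa}$ on $I\times\Sph$, so that $e^{2\tau}|v|^2=p\Lambda\widetilde W^{p-1}$. Let $\widehat W:=\min\{W,\widetilde W\}$ on $J$ and $\widehat W:=0$ elsewhere. Lemma \ref{neumann}(b), applied to $\widehat W$, gives
\[
\cM_J(W)=1=W_I[v]-t_I[v]\leq\cM_J(\widehat W)+(W-\widehat W)_I[v]\,.
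\]
We now use $a^p-b^p-pb^{p-1}(a-b)\geq(a-b)^p$ for $a\geq b\geq0$. With $\tilde w:=\langle(W-\widetilde W)_+^p\rangle^{1/p}$ we obtain
\begin{equation}\label{eq:excess}
\Lambda\int_J\tilde w^pe^{-2\tau}d\tau\leq W_{(\tau_1,\infty)}[v]\leq w_*(1-\chi)\bar m\,e^{-2(\alpha+1)\tau_1}.
\end{equation}
By the inequalities of Minkowski and H\"older on $\Sph$,
\begin{equation}\label{eq:split}
w\leq c\,y^{1/\kappa}+\tilde w\,.
\end{equation}

\emph{Step 3. Reduction to one dimension.} Let $\sigma$ be the point of $\overline J$ closest to $\tau_c$. Suppose that $t_J-W_J$ is negative definite on a two-dimensional space. After a small perturbation of this space, evaluation at $\sigma$ is injective on it. So it has a basis $v_1,v_2$ such that $v_1(\sigma),v_2(\sigma)$ are orthonormal.

Let $\sigma_1(\tau)\geq\sigma_2(\tau)\geq0$ be the singular values of the pair $(v_1(\tau),v_2(\tau))$. Both equal $1$ at $\tau=\sigma$. The vector of singular values is $1$-Lipschitz with respect to the Hilbert-Schmidt norm, so $\sigma_1'^2+\sigma_2'^2\leq\|v_1'\|_\Sigma^2+\|v_2'\|_\Sigma^2$. Proposition \ref{two}(c) therefore gives
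\[
\int_J\big(\sigma_1'^2-\vartheta w\sigma_1^2+\sigma_2'^2+\beta^2\sigma_2^2\big)d\tau<0\,.
\]
On a component $J'$ of $J\setminus\{\sigma\}$ of length $\ell$, the terms with $\sigma_2$ contribute at least $\beta\tanh(\beta\ell)$. We thus reach a contradiction once we prove, for each component and all $F\in H^1(J')$, that
\begin{equation}\label{eq:side}
\vartheta\int_{J'}wF^2d\tau\leq\int_{J'}F'^2d\tau+\beta\tanh(\beta\ell)F(\sigma)^2.
\end{equation}

If $\ell\leq\ell_*$, we use the first bound in Lemma \ref{bargmann}, with $\coth(\beta\ell)/\beta$ in place of $x_0$. Since $\vartheta w\leq5/8$ and $\ell\coth(\beta\ell)$ is increasing, \eqref{eq:side} follows from \eqref{eq:param}. If $\ell>\ell_*$, it suffices by \eqref{eq:param} to prove \eqref{eq:side} with $1/x_0$ in place of $\beta\tanh(\beta\ell)$. We do this next.

\emph{Step 4. The inner component.} Let $J'=(\tau_0,\sigma)$, so that $\sigma\leq\tau_c$. Apply Lemma \ref{neumann}(a) to functions $F\phi$ and to $g:=\vartheta w\mathbf 1_J$. Since $\cM_J(W)=1$, this shows that the assumption of Lemma \ref{riccati} holds with $E=\vartheta^p$. By \eqref{eq:param} we have $\tau_D-\sigma\geq x_0$, and \eqref{eq:side} follows.

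\emph{Step 5. The outer component.} Let $J'=(\sigma,\tau_1)$, so that $\sigma\geq\tau_c$. Put $x:=\tau-\sigma$ and normalize $F$ as in Lemma \ref{bargmann}. The second bound in that lemma gives $\int_{J'}c\,y^{1/\kappa}F^2\leq A_1\chi^{1/\kappa}$, where
\[
A_1:=c\,\big(\bar me^{-2\alpha\tau_c}\big)^{1/\kappa}\Big(\frac{\kappa-1}{2\alpha}\Big)^{1-1/\kappa}\Big\|x_0+\frac{\kappa-1}{4\alpha}X\Big\|_3\,.
\]
For $\tilde w$ we use the first bound, together with $x_0+x\leq\frac p{2\alpha e}e^{2\alpha(x_0+x)/p}$ and
\[
\int_0^\ell\tilde w\,e^{2\alpha x/p}dx\leq\Big(\int_0^\ell\tilde w^pe^{-2x}dx\Big)^{1/p}\Big(\frac\kappa{2\alpha+2}\Big)^{\kappa/p}e^{2(\alpha+1)\ell/p}.
\]
By \eqref{eq:excess} the dependence on $\ell$ cancels. Since $1/\Lambda=pc^\kappa$, we find $\int_{J'}\tilde wF^2\leq A_2(1-\chi)^{1/p}$, where
\[
A_2:=\frac p{2\alpha e}\big(pw_*\bar me^{2\alpha(x_0-\tau_c)}\big)^{1/p}\Big(\frac{c\kappa}{2\alpha+2}\Big)^{\kappa/p}.
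\]
By \eqref{eq:split}, $\chi^{1/\kappa}\leq\chi^{1/p}$ and Schwarz's inequality,
\[
\int_{J'}wF^2d\tau\leq2^{1/2-1/p}(A_1^2+A_2^2)^{1/2}.
\]
So \eqref{eq:side} follows from
\begin{equation}\label{eq:numerical}
2^{1-2/p}\vartheta^2(A_1^2+A_2^2)<1\,,
\end{equation}
which is verified in Appendix \ref{app:cut}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
We may assume that $\lambda_1(\tau_0)>0$. By Lemma \ref{neumann}(b) there is a finite $\tau_1$ with $\cM_{(\tau_0,\tau_1)}(W)=\lambda_1(\tau_0)$. By Lemma \ref{cut}, the form $t-W$ on $(\tau_0,\tau_1)$ is non-negative on a subspace of codimension at most one. Hence $\lambda_{j+1}(\tau_0)\leq\lambda_j(\tau_1)$ for all $j$. We repeat the construction starting from $\tau_1$, and continue as long as $\lambda_1$ is positive. This gives
\[
\lambda_j(\tau_0)\leq\lambda_1(\tau_{j-1})=\cM_{(\tau_{j-1},\tau_j)}(W)
\]
whenever $\lambda_j(\tau_0)>0$. It remains to sum over $j$.
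\end{proof}

\section{Proof of the Sharp Inequality}\label{sec:proof}

We now remove the restriction $W\leq w_*$. As in \cite{FGL}, we maximize a sum of finitely many eigenvalues. The maximizing potential is controlled by the density of its eigenfunctions, and we bound that density by Bessel's inequality.

Let $P_t$ be the kernel of $\exp(-t(-\Delta)^s)$ and $\delta:=(d-2s)/2$. We use the diamagnetic inequalities (see \cite{FLS,Fr})
\begin{equation}\label{eq:diamag}
|e^{-t|D-A|^{2s}}u|\leq P_t*|u|,\qquad|e^{-tH_{s,A}}u|\leq e^{-tH_s}|u| .
\end{equation}
For qualitative purposes only, we also use the heat kernel bound of \cite{BGJP},
\begin{equation}\label{eq:bgjp}
e^{-tH_s}(x,x')\leq C\Big(1+\frac{t^{\delta/2s}}{|x|^{\delta}}\Big)\Big(1+\frac{t^{\delta/2s}}{|x'|^{\delta}}\Big)\min\Big\{t^{-\kappa},\frac t{|x-x'|^{d+2s}}\Big\}.
\end{equation}

\begin{lemma}\label{excessive}
For all $t>0$ one has $P_t*|x|^{-d/2-2s}\leq\eta\,|x|^{-d/2-2s}$, where $\eta=1$ if $d\geq4$ and $\eta=5/4$ if $d\leq3$.
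\end{lemma}

\begin{proof}
If $d\geq8s$, then $|x|^{-d/2-2s}$ equals $(-\Delta)^{-s}$ applied to a positive measure. So the bound holds with constant $1$.

Let $d=3$ and $s\leq1/2$. By subordination, $P_t$ is an average of Poisson kernels. By Jensen's inequality it therefore suffices to treat the Poisson kernel and the function $|x|^{-5/2}$. With $\omega:=\arctan(|x|/t)$, the Fourier transform shows that their convolution is
\[
\sqrt2\,(\sin\omega)^{3/2}\sin(3\omega/2)\,|x|^{-5/2}.
\]
The prefactor is largest at $\omega=2\pi/5$, where it equals $1.247\ldots$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Optimality follows from the definition of $L:=L^{(1)}_{d,s}$, so we need only prove the inequality.

\emph{Step 1.} It suffices to prove Corollary \ref{kinetic} for $u_j\in C_0^\infty(\R^d\setminus\{0\})$. If $A_n\to A$ in $L^2_{\rm loc}$, then $(D-A_n)^2\to(D-A)^2$ in the strong resolvent sense \cite{Si}. Since $\|(D-A_n)u_j\|$ stays bounded and $s<1$, it follows that $h_{s,A_n}[u_j]\to h_{s,A}[u_j]$. So we may take $A\in C_0^\infty$. Subtracting the gradient of $\int_0^1x\cdot A(tx)\,dt$, we arrive at a smooth bounded $A$ with $x\cdot A=0$.

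By \eqref{eq:legendre} it is now enough to prove \eqref{eq:main} for $0\leq V\leq n\mathbf 1_\Omega$, where $\Omega:=\{1/n\leq|x|\leq n\}$ and $n$ is arbitrary.

\emph{Step 2.} Let $-E_j(V)$ be the negative eigenvalues of $H_{s,A}-V$ in increasing order, completed by zeros. Fix $N$ and consider
\[
\mathcal F(V):=\sum_{j=1}^NE_j(V)-L\int V^pdx,\qquad0\leq V\leq n\mathbf 1_\Omega\,.
\]
By \eqref{eq:diamag} and \eqref{eq:bgjp}, $\mathbf 1_\Omega e^{-tH_{s,A}}$ is Hilbert-Schmidt, so $\mathbf 1_\Omega(H_{s,A}+1)^{-1/2}$ is compact. Hence each $E_j$ is weak-$*$ continuous, and $\mathcal F$ has a maximizer $V$. We must show that $\mathcal F(V)\leq0$.

Let $u_j$ be orthonormal eigenfunctions for those $j\leq N$ with $E_j>0$, and put $\rho:=\sum|u_j|^2$. By the variational principle, $V$ maximizes $\int(V\rho-LV^p)\,dx$ in its class. Therefore $pLV^\kappa\leq\rho$. In terms of the function $W$ in \eqref{eq:VW}, this gives
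\begin{equation}\label{eq:EL}
\|W\|_\infty\leq c\,\big(|\Sph|M^2/s\big)^{1/\kappa},\qquad M:=\big\||x|^{d/2}\sqrt\rho\big\|_\infty\,.
\end{equation}

The number $M$ is finite. Indeed, $|u_j|\leq e^ne^{-H_s}|u_j|$ and \eqref{eq:bgjp} give $|u_j|\leq C(1+|x|^{-\delta})$. Then $|u_j|\leq(H_s+E_j)^{-1}V|u_j|$ and \eqref{eq:bgjp} give $u_j=O(|x|^{-d-2s})$ at infinity.

\emph{Step 3.} Let $B:=|D-A|^{2s}$. For $T>0$ we have Duhamel's formula
\[
u_j=e^{-T(B+E_j)}u_j+\int_0^Te^{-t(B+E_j)}\big(\CH|x|^{-2s}+V\big)u_j\,dt\,.
\]
To justify it, pair $u_j$ with $e^{-t(B+E_j)}\psi$, where $\psi\in C_0^\infty$, and differentiate in $t$. These functions are bounded and lie in $\dom B$. Since $4s<d$, they also lie in $\dom H_{s,A}$.

We take the $\ell^2$-norm in $j$. By \eqref{eq:diamag} and Bessel's inequality, the first term contributes at most $\|P_T\|_2$. For the second we use Minkowski's inequality and Lemma \ref{excessive}. With $Q:=\eta\,\CH(1+\nu\|W\|_\infty)$ the result is
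\[
\sqrt{\rho(x)}\leq\|P_T\|_2+TQM|x|^{-d/2-2s}.
\]
Choose $T=T_0|x|^{2s}$ with $T_0Q=3/5$. Then
\[
M^2\leq\frac{25}4\|P_{T_0}\|_2^2=\frac{25}4\,\frac{|\Sph|\,\Gamma(\kappa)}{2s(2\pi)^d(2T_0)^\kappa}\,.
\]

We insert this and Lemma \ref{trial} in \eqref{eq:EL}. By concavity of the digamma function $\psi=\Gamma'/\Gamma$, we have $\CH^\kappa\leq2^de^{d\psi(d/4)}$. We obtain $\|W\|_\infty\leq\Theta(1+\nu\|W\|_\infty)$, where
\begin{equation}\label{eq:Theta}
\Theta:=\frac{5\eta}6\,\frac{r^2}{\kappa^2}\big(Z_d\,\kappa\,\Gamma(\kappa+1)^2\big)^{1/\kappa},\qquad Z_d:=\frac{25\,e^{d\psi(d/4)}}{4\,\Gamma(d/2+1)^2}\,.
\end{equation}
In Appendix \ref{app:sup} we check that $\nu\Theta<1$ and $\Theta/(1-\nu\Theta)<3/5$. Thus $W\leq w_*$.

\emph{Step 4.} Choose $\tau_0$ to the left of the support of $W$. Since $a_\tau\geq0$, formula \eqref{eq:dict} and the min-max principle give $E_j(V)\leq\nu\CH\lambda_j(\tau_0)$. Proposition \ref{bounded} and \eqref{eq:dict} now show that $\mathcal F(V)\leq0$. Since $N$ is arbitrary, the theorem follows.
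\end{proof}

\section{Extension to Higher Powers}\label{sec:higher}

For $s>1$ the heat kernel of $(-\Delta)^s$ is not positive. Negative powers of the magnetic Laplacian are still diamagnetic, however, and this is enough. We start from the inequality
\begin{equation}\label{eq:sss}
(-\Delta)^s-\CH|x|^{-2s}\geq K(-\Delta)^t-1,\qquad0<t<s<d/2,
\end{equation}
where $K=K(d,s,t)>0$. It is due to Solovej, S\o rensen and Spitzer \cite{SSS} for $d=3$, $s=1/2$, and to Frank \cite{Fr} in general.

\begin{proof}[Proof of Theorem \ref{higher}]
\emph{Step 1.} Let $B:=(D-A)^2$. Fix $t\in(s-1,s)$ with $d/2t-d/2s<\gamma$, and put
\[
f(\lambda):=\lambda^s-K\lambda^t,\qquad g(\lambda):=(\lambda+M)^{-s}+K(\lambda+M)^{t-2s}.
\]
Since $s>1$, we can choose $M$ so large that $KM^{t-s}\leq1$ and $f(\lambda+M)\geq f(\lambda)+1$ for all $\lambda\geq0$. For $0\leq a\leq1$ one has $1-a\leq(1+a)^{-1}\leq1-a/2$. Using also $t>s-1$, we find a constant $K'$ with
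\[
f(\lambda)+1\leq1/g(\lambda)\leq\lambda^s-\tfrac K4\lambda^t+K' .
\]
The left inequality and \eqref{eq:sss} give $\big\||x|^{-s}g(-\Delta)|x|^{-s}\big\|\leq\CH^{-1}$. The function $g$ is the Laplace transform of a positive function, so $|g(B)u|\leq g(-\Delta)|u|$. Hence the same norm bound holds for $g(B)$, that is, $\CH|x|^{-2s}\leq1/g(B)$. We now use the right inequality. Since $A$ is arbitrary we may also rescale, and we obtain
\begin{equation}\label{eq:sssmag}
B^s-\CH|x|^{-2s}\geq K''E^{1-t/s}B^t-E,\qquad E>0,
\end{equation}
with $K''>0$ independent of $A$ and $E$.

\emph{Step 2.} For $V\geq0$, the operator $B^t-V$ has at most $C\int V^{d/2t}dx$ negative eigenvalues. We recall the argument, which is Rumin's \cite{Ru} (see also \cite{Fr2}). Let $\Pi_E$ be the spectral projection of $B^t$ for $[0,E]$. The diamagnetic bound on $e^{-\tau B}$ and a dyadic decomposition give $\|\Pi_EB^{-t/2}\|_{2\to\infty}^2\leq CE^{d/2t-1}$.

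In an $N$-dimensional space on which $B^t-V$ is negative, choose $u_j$ such that the $B^{t/2}u_j$ are orthonormal. With $\rho:=\sum|u_j|^2$, Bessel's inequality gives
\begin{align*}
N=\int_0^\infty\sum_j\|(1-\Pi_E)u_j\|^2dE&\geq\int_{\R^d}\int_0^\infty\Big(\sqrt\rho-\sqrt{CE^{d/2t-1}}\Big)_+^2dE\,dx\\
&=C'\int\rho^{d/(d-2t)}dx\,.
\end{align*}
Since $N\leq\int V\rho\,dx$, the claim follows from H\"older's inequality.

\emph{Step 3.} We conclude as in \cite{Fr}. By \eqref{eq:sssmag} and Step 2, the number of min-max values below $-2E$ is at most
\[
CE^{d/2s-d/2t}\int(V-E)_+^{d/2t}dx .
\]
Integration against $E^{\gamma-1}dE$ gives \eqref{eq:hlt}. The integral converges at $E=0$ by the choice of $t$.
\end{proof}

\appendix

\section{The Numerical Constants}\label{app}

\subsection{Proof of \eqref{eq:gap}}\label{app:gap}

Let $R:=\Psi_1(0)/\Psi_0(0)$. In terms of the digamma function,
\[
\log R=2\int_{d/4-s/2}^{d/4+s/2}\big(\psi(x+\tfrac12)-\psi(x)\big)dx\,.
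\]
By concavity of $\psi$ the integrand is at least $1/(2x)$, so $R\geq p/(\kappa-1)$. With \eqref{eq:nu} this gives $T_1(0)=(R-1)/\nu\geq2(\kappa-1)\geq4$.

Since $n_{1,j}+2\leq n_{1,j+1}$, formula \eqref{eq:product} gives $1+\nu T_1(-G)\geq R(1-G/n_{1,0}^2)$. It thus suffices to show that
\begin{equation}\label{eq:Gcond}
G\leq n_{1,0}^2\big(1-(1+\nu w_*)/R\big).
\end{equation}
If $\kappa\geq4$, then $(1+\nu w_*)/R\leq(\kappa-0.8)/p$ and $n_{1,0}\geq\kappa$. So the right side is at least $1.8\kappa^2/p\geq5.76$.

Let $d=3$ and $s\leq1/2$. The integrand above is convex, so
\[
\log R\geq2s\big(\psi(\tfrac54)-\psi(\tfrac34)\big)=2s(4-\pi).
\]
Moreover $\nu w_*\leq0.3s$ and $n_{1,0}\geq2/s$. The right side of \eqref{eq:Gcond} is therefore at least $4s^{-2}(1-e^{-1.416s})$. This function is decreasing and exceeds $8.1$ at $s=1/2$.

\subsection{Proof of \eqref{eq:numerical}}\label{app:cut}

Suppose that $c\leq C/\kappa^2$, and put $u:=1/\kappa$. Rearranging factors, we get $2^{-1/p}A_i\leq B_i$ with
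\begin{align*}
B_1&:=2^{1/(\kappa p)}\,\frac C{2\alpha}\,\Phi(u)\,\Big\|x_0u+\frac{1-u}{4\alpha}X\Big\|_3,\\
\Phi(u)&:=\big(\alpha\bar me^{-2\alpha\tau_c}\big)^uu^u(1-u)^{1-u},\\
B_2&:=\frac{Cr}{4e\alpha(\alpha+1)}\Big(\frac{\kappa p\,w_*\bar m(\alpha+1)e^{2\alpha(x_0-\tau_c)}}C\Big)^{1/p}.
\end{align*}
Here $\|a+bX\|_3^3=a^3+3a^2b+6ab^2+6b^3$.

We use the five intervals in the table below. The function $C_0$ of Lemma \ref{trial} is increasing on $[3,\infty)$, because
\[
\kappa^2(\log C_0)'\geq\kappa\psi(\kappa+1)-\log\Gamma(\kappa+1)+\log2-2,
\]
and the right side is increasing and positive at $\kappa=3$. So on a bounded interval we may take for $C$ an upper bound for $C_0$ at the right endpoint. On the last interval we take $C=6$.

For fixed $C$, the quantities $\vartheta$, $B_1$ and $B_2$ are largest at the left endpoint of each interval. This is clear for $\vartheta$, $r$ and $2^{1/(\kappa p)}$. For the other factors we argue as follows.
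\begin{itemize}
\item The norm in $B_1$ is convex in $u$. Its derivative at $u=0$ is non-negative, since $x_0\geq3/(4\alpha)$.
\item The function $\Phi$ is log-convex with $\Phi(0)=1$, and $\Phi>1.3$ at each of the five left endpoints.
\item The last factor in $B_2$ has the form $(Z\kappa p)^{1/p}$ with $Z\geq1$. This decreases for $\kappa\geq3$, since $\log(\kappa p)\geq2+1/\kappa$.
\end{itemize}
The values at the left endpoints, rounded up, are
\[
\begin{array}{c|ccccc}
\kappa&C&B_1&B_2&\vartheta&2\vartheta^2(B_1^2+B_2^2)\\\hline
{[3,3.25]}&2.65&0.50&0.43&1.04&0.95\\
{[3.25,4)}&2.91&0.50&0.43&1.04&0.95\\
{[4,5]}&3.27&0.53&0.43&1.025&0.98\\
{[5,8]}&4.37&0.54&0.41&1.02&0.96\\
{[8,\infty)}&6&0.52&0.33&1.01&0.78
\end{array}
\]
The last column proves \eqref{eq:numerical}.

\subsection{The constant in \eqref{eq:Theta}}\label{app:sup}

Write $\Gamma(\kappa+1)=\sqrt{2\pi\kappa}\,(\kappa/e)^\kappa e^{b(\kappa)}$, where Binet's function $b$ is positive and decreasing. Then
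\[
\kappa^{-2}\big(Z\kappa\,\Gamma(\kappa+1)^2\big)^{1/\kappa}=\exp\Big(-2+\frac{\log(2\pi Z\kappa^2)+2b(\kappa)}\kappa\Big),
\]
which is decreasing in $\kappa$ as soon as $2\pi Z\kappa^2\geq e^2$.

For $d=2,3$ one has $Z_d\leq0.137$. Evaluating at $Z=0.137$ and $\kappa=3$ gives $\Theta\leq0.506$. In this case $\nu\leq1/4$.

For $d\geq4$ one has $\kappa\geq4$. The bound $\psi(x)\leq\log x-1/(2x)$ and Stirling's formula give
\[
Z_d\leq\frac{25}{4\pi e^2d}\Big(\frac e2\Big)^d\leq0.075\Big(\frac e2\Big)^d .
\]
Moreover $(e/2)^{d/\kappa}\leq e^2/4$. Evaluating at $Z=0.075$ and $\kappa=4$ gives $\Theta\leq0.546$. In this case $\nu\leq1/9$.

In both cases $\nu\Theta<1$ and $\Theta/(1-\nu\Theta)<0.59$.

\begin{thebibliography}{DFLNN}

\bibitem[Ba]{Ba} V.~Bargmann, \emph{On the number of bound states in a central field of force}. Proc. Nat. Acad. Sci. U.S.A. \textbf{38} (1952), 961--966.

\bibitem[BGJP]{BGJP} K.~Bogdan, T.~Grzywny, T.~Jakubowski, D.~Pilarczyk, \emph{Fractional Laplacian with Hardy potential}. Comm. Partial Differential Equations \textbf{44} (2019), 20--50.

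\bibitem[CS]{CS} L.~Caffarelli, L.~Silvestre, \emph{An extension problem related to the fractional Laplacian}. Comm. Partial Differential Equations \textbf{32} (2007), 1245--1260.

\bibitem[CGW]{CGW} B.~Chen, Y.~Guo, S.~Wu, \emph{Optimizers of the finite-rank Hardy-Lieb-Thirring inequality for Hardy-Schr\"odinger operator}. arXiv:2509.17307.

\bibitem[DFLNN]{DFLNN} G.~K.~Duong, R.~L.~Frank, T.~M.~T.~Le, P.~T.~Nam, P.-T.~Nguyen, \emph{Cwikel-Lieb-Rozenblum type inequalities for Hardy-Schr\"odinger operator}. arXiv:2312.16482.

\bibitem[EF]{EF} T.~Ekholm, R.~L.~Frank, \emph{On Lieb-Thirring inequalities for Schr\"odinger operators with virtual level}. Comm. Math. Phys. \textbf{264} (2006), 725--740.

\bibitem[FF]{FF} M.~M.~Fall, V.~Felli, \emph{Unique continuation property and local asymptotics of solutions to fractional elliptic equations}. Comm. Partial Differential Equations \textbf{39} (2014), 354--397.

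\bibitem[Fr1]{Fr} R.~L.~Frank, \emph{A simple proof of Hardy-Lieb-Thirring inequalities}. Comm. Math. Phys. \textbf{290} (2009), 789--800.

\bibitem[Fr2]{Fr2} R.~L.~Frank, \emph{Cwikel's theorem and the CLR inequality}. J. Spectr. Theory \textbf{4} (2014), 1--21.

\bibitem[FGL]{FGL} R.~L.~Frank, D.~Gontier, M.~Lewin, \emph{Optimizers for the finite-rank Lieb-Thirring inequality}. arXiv:2109.05984.

\bibitem[FI]{FI} R.~L.~Frank, P.~Ivanisvili, \emph{The sharp Lieb-Thirring inequality in two dimensions at small exponents}. arXiv:2612.36743.

\bibitem[FLS]{FLS} R.~L.~Frank, E.~H.~Lieb, R.~Seiringer, \emph{Hardy-Lieb-Thirring inequalities for fractional Schr\"odinger operators}. J. Amer. Math. Soc. \textbf{21} (2008), 925--950.

\bibitem[GWZ]{GWZ} Y.~Guo, S.~Wu, H.~Zhang, \emph{Uniqueness and nondegeneracy of ground states for critical-Hardy fractional equations}. arXiv:2611.13674.

\bibitem[He]{He} I.~W.~Herbst, \emph{Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$}. Comm. Math. Phys. \textbf{53} (1977), 285--294.

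\bibitem[HLT]{HLT} D.~Hundertmark, E.~H.~Lieb, L.~E.~Thomas, \emph{A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator}. Adv. Theor. Math. Phys. \textbf{2} (1998), 719--731.

\bibitem[LT]{LT} E.~H.~Lieb, W.~Thirring, \emph{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}. In: Studies in Mathematical Physics, Princeton Univ. Press, 1976, 269--303.

\bibitem[OA]{OA} OpenAI, \emph{Sharp one-dimensional Lieb-Thirring constants}. Preprint (2026), github.com/openai/math.

\bibitem[RS]{RS} L.~Read, M.~R.~Schulz, \emph{The sharp one-dimensional Lieb-Thirring inequality for the sum of eigenvalues}. arXiv:2609.10478.

\bibitem[Ru]{Ru} M.~Rumin, \emph{Balanced distribution-energy inequalities and related entropy bounds}. Duke Math. J. \textbf{160} (2011), 567--597.

\bibitem[Si]{Si} B.~Simon, \emph{Maximal and minimal Schr\"odinger forms}. J. Operator Theory \textbf{1} (1979), 37--47.

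\bibitem[SSS]{SSS} J.~P.~Solovej, T.~\O.~S\o rensen, W.~L.~Spitzer, \emph{Relativistic Scott correction for atoms and molecules}. Comm. Pure Appl. Math. \textbf{63} (2010), 39--118.

\bibitem[ST]{ST} P.~R.~Stinga, J.~L.~Torrea, \emph{Extension problem and Harnack's inequality for some fractional operators}. Comm. Partial Differential Equations \textbf{35} (2010), 2092--2122.

\bibitem[We]{We} T.~Weidl, \emph{On the Lieb-Thirring constants $L_{\gamma,1}$ for $\gamma\geq1/2$}. Comm. Math. Phys. \textbf{178} (1996), 135--146.

\bibitem[Ya]{Ya} D.~Yafaev, \emph{Sharp constants in the Hardy-Rellich inequalities}. J. Funct. Anal. \textbf{168} (1999), 121--144.

\end{thebibliography}

\end{document}
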